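\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\done}{\hfill$\Box$\par\medskip}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\pfof}[1]{\medskip\noindent{\bf Proof of Theorem~\ref{#1}}\par\smallskip\noindent}
\newcommand{\claim}[2]{\par\medskip\noindent\emph{Claim (#1). #2}\par\smallskip\pf}
\newcommand{\claimend}[1]{\par\noindent\emph{End of Claim (#1).}\par\medskip}
\newcommand{\cO}{{\cal O}}
\newcommand{\tO}{\tilde{\cal O}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\slk}{\mathrm{sl}}

\begin{document}

\title{An $\cO(|E|+|V|^{5/3+o(1)})$ algorithm for the weighted stable set problem in claw-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nobili and Sassano solved the Maximum Weight Stable Set (MWSS) problem in a claw-free graph $G(V,E)$ in $\cO(|V|^2\log|V|)$ time, which is what the classical weighted matching algorithms need on line graphs. We give a strongly polynomial Las Vegas algorithm which, for arbitrary real weights, takes expected time $\cO(|E|+|V|^{5/3+o(1)})$. This is always $\cO(|V|^2)$, and it is linear in the size of the graph when $|E|\ge|V|^{5/3+\varepsilon}$. The main step is an algorithm for real-weighted matching in general graphs with $m$ edges that takes expected time $m^{5/3+o(1)}$. It calls the recent almost-linear time algorithm for cardinality matching as a black box. With the algorithm of Micali and Vazirani instead, the exponent $5/3$ becomes $11/6$.

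\smallskip\noindent{\bf Keywords:} claw-free graphs, stable set, matching, strongly polynomial algorithms
\end{abstract}

\section{Introduction}

Given a graph $G(V,E)$ and real node weights $w$, the \emph{Maximum Weight Stable Set (MWSS) problem} is to find a heaviest set of pairwise non-adjacent nodes. On line graphs it is the weighted matching problem. Minty \cite{Minty}, with a correction by Nakamura and Tamura \cite{NT}, showed that it remains polynomial on claw-free graphs. Faenza, Oriolo and Stauffer \cite{FOS} reached $\cO(|V|(|E|+|V|\log|V|))$ time. They cut the graph into \emph{strips}, solve the problem in each strip, and combine the answers by one weighted matching computation on $\cO(|V|)$ edges. Nobili and Sassano \cite{NS16,NS17,NS} accelerated the first two steps and obtained $\cO(|V|^2\log|V|)$, the best published bound we know of.

The bottleneck is now the matching problem. For $n$ nodes, $m$ edges and real weights, the standing bound is Gabow's $\cO(n(m+n\log n))$ \cite{Gabow18}. Scaling gives $\cO(m\sqrt n\log(nW))$ for integer weights of size at most $W$ \cite{DPS}, but this is not strongly polynomial. Almost-linear time has recently been reached for cardinality matching \cite{OAI} and for shortest paths with real lengths \cite{HLLZ}. Neither result covers weighted matching.

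Our algorithms access weights only through additions, subtractions, halvings and comparisons, each of unit cost. They are randomized and always return an optimal solution.

\begin{Theorem}\label{Main}
The MWSS problem in a claw-free graph $G(V,E)$ with real weights can be solved in expected time $\cO(|E|+|V|^{5/3+o(1)})$.
\end{Theorem}

\begin{Theorem}\label{Matching}
Let $1\le\kappa\le3/2$, and suppose that a maximum cardinality matching of a graph with $m$ edges can be found in expected time $m^{\kappa+o(1)}$. Then a maximum weight matching, for real weights, can be found in expected time $m^{(4+\kappa)/3+o(1)}$.
\end{Theorem}

Micali and Vazirani \cite{MV} give $\kappa=3/2$. The preprint \cite{OAI} gives an algorithm that always stops in $(n+m)^{1+o(1)}$ time and returns a maximum matching with probability at least $2/3$. One search for an augmenting path checks its answer, so repetition gives $\kappa=1$. This is our only use of \cite{OAI}.

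Like Tardos \cite{Tardos}, we solve a rounded instance and use its dual solution to discard edges. The difficulty is to discard a number of edges proportional to the work done. We first change the costs by a node potential, so that the rounded instance has some number $b$ of non-zero costs and solving it removes nearly $b$ edges (Section~\ref{Pot}). We then try to solve this sparse instance by scaling and by short, randomly stopped searches (Section~\ref{Few}). This succeeds if some optimal dual solution vanishes on most of the graph. When it fails, we obtain a dual solution along which the graph splits into much smaller parts (Section~\ref{Dec}). Section~\ref{Alg} balances the two outcomes. Section~\ref{Strips} implements the other steps of Nobili and Sassano in linear time, so that they do not dominate.

\section{Notation and Background}

In Sections 2--6, $H$ is a graph with $n$ nodes and $m$ edges, possibly parallel, and without isolated nodes. The symbol $\tO$ hides powers of $\log m$, and $\vol(U)$ is the sum of the degrees of the nodes in $U$. An \emph{instance} $(H,c)$ consists of real edge costs $c$ and a known perfect matching; we look for a cheapest perfect matching. A graph is \emph{factor-critical} if deleting any one node leaves a graph with a perfect matching.

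A \emph{potential} $\pi:V(H)\to\mathbb R$ defines the equivalent costs $c^\pi(uv)=c(uv)-\pi(u)-\pi(v)$. For $x\ge0$ put
\[
\nu_\pi(x)=|\{e:|c^\pi(e)|>x\}|,\qquad \beta(x)=\min_\pi\nu_\pi(x).
\]

\begin{Definition}(\emph{State, certificate})
A \emph{state} consists of a matching $M$, reals $y_v$, a laminar family of odd sets of at least three nodes (\emph{blossoms}), and a real $z_B>0$ for each blossom $B$, such that:
\begin{description}
\item[(i)] each edge $uv$ has \emph{slack} $\slk(uv)=c(uv)-y_u-y_v-\sum_{B:uv\in\delta(B)}z_B\ge0$, and the edges of $M$ are \emph{tight}, that is, have slack zero;
\item[(ii)] each blossom $B$ contains $(|B|-1)/2$ edges of $M$, and its tight edges form a factor-critical graph once the maximal blossoms properly contained in $B$ are shrunk.
\end{description}
A node missed by $M$ is \emph{exposed}. A \emph{certificate} is a state without exposed nodes.
\end{Definition}

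The \emph{tight graph} consists of the tight edges, with all maximal blossoms shrunk. Put $Y(v)=y_v+\sum_{B\ni v}z_B$ and $D=\sum_vy_v+\sum_Bz_B$. For every matching $M'$ that misses exactly the set $X$, and every edge $uv$,
\begin{gather}
c(M')+\sum_{x\in X}Y(x)-D=\sum_{e\in M'}\slk(e)+\sum_Bz_B\bigl(|M'\cap\delta(B)|+|X\cap B|-1\bigr),\label{gap}\\
c(uv)=\slk(uv)+Y(u)+Y(v)-2\sum_{B\ni u,v}z_B.\label{edge}
\end{gather}
All terms on the right of (\ref{gap}) are non-negative, and they vanish for $M'=M$. So the matching of a certificate is optimal. To \emph{solve} an instance means to find a certificate. We use two standard operations on states.

\smallskip\noindent\emph{Freeing a node $x$.} Unmatch the edge of $M$, if any, that leaves the maximal blossom containing $x$ (or $x$ itself, if it lies in no blossom). Rematch inside that blossom so that $x$ is exposed, and discard the blossoms containing $x$. This takes linear time and gives a state with the same $y$ and at most two more exposed nodes. Now $x$ can be deleted, or the costs of its edges can be changed if $y_x$ is lowered enough.

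\smallskip\noindent\emph{Searching from an exposed node $x$} \cite{Edmonds}, \cite[Ch.~26]{Schrijver}. One grows an alternating tree rooted at $x$ in the tight graph, shrinking odd cycles. A \emph{dual step} raises the variables of the maximal outer sets and lowers those of the inner ones by the same amount. A set with $z=0$ does not count as a blossom. We need the following facts.
\begin{itemize}
\item An outer node stays outer. Only edges at outer nodes are scanned, and all of them are scanned before a dual step.
\item The search ends with an augmentation when it reaches another exposed node. Until then the variables of that node and of its blossoms do not change. This ending must occur if $H$ has a perfect matching.
\item The search can be stopped at any moment, leaving a state. Any outer node can then be made exposed in place of $x$.
\item With the priority queues of \cite{GMG}, built only for the nodes that are met, the time is $\tO(1)$ per scanned edge and per node initially in a blossom.
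\end{itemize}
A new node can be inserted as an exposed node with a low value of $y$. Hence we have the following.

\begin{Lemma}\label{Update}
A state of an instance with $k$ exposed nodes can be turned into a certificate in $\tO(km)$ time. If two instances with $\cO(m)$ edges differ by $k$ insertions or deletions of nodes and changes of an edge cost, then a certificate of one gives a certificate of the other in $\tO(km)$ time.
\end{Lemma}

The next lemma follows Gabow \cite{Gabow85} and Cygan, Gabow and Sankowski \cite{CGS}.

\begin{Lemma}\label{Critical}
Let $J$ be a factor-critical graph with edge costs $c$, let $a$ be a node, and let $f(v)$ be the least cost of a perfect matching of $J-v$. In $\tO(|E(J)|)$ time:
\begin{description}
\item[(i)] from a certificate of $J-a$ we can compute $f$, and an optimal matching of $J-v$ for any one node $v$;
\item[(ii)] from $f$ and an optimal matching of $J-a$ we can compute a certificate of $J-a$.
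\end{description}
\end{Lemma}

\pf (i) Insert $a$ and search from it until $V(J)$ is a single outer set. This must happen. Otherwise some dual step would be unbounded, and deleting the non-empty set $A$ of inner nodes would leave at least $|A|+1$ odd components, which is impossible in a factor-critical graph. Now, for each $v$, rematching gives a matching that misses only $v$ and makes the right side of (\ref{gap}) zero. It is optimal, and $f(v)=D-Y(v)$.

(ii) Consider a state as in (i), and regard $V(J)$ as one more blossom, with $z=0$. Put $h(B)=2D-2\sum_{B'\supseteq B}z_{B'}$, which is strictly increasing under inclusion. By (\ref{edge}),
\[
c(uv)+f(u)+f(v)=h(B_{uv})+\slk(uv),
\]
where $B_{uv}$ is the smallest blossom containing $u$ and $v$. The tight edges inside a blossom connect it. So the blossoms are exactly the non-singleton components of the graphs $\{uv:c(uv)+f(u)+f(v)\le t\}$, and $B$ first appears at $t=h(B)$. Sorting the edges therefore recovers the blossoms and $h$ from $f$, and hence $z$, $D$ and $y$. By (\ref{gap}), the given matching forms a state with them. One unweighted search inside each blossom, with its children shrunk, restores its odd cycles. Finally, free and delete $a$.
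\done

\section{Cores and Decomposition}\label{Dec}

If $H$ is connected and bipartite, a \emph{shift} adds a number to $y$ on one side and subtracts it on the other. It changes no slack. Other graphs admit no shifts.

\begin{Definition}(\emph{Core})
An \emph{$s$-core} of a state is a set $Z$ with $\vol(V(H)\setminus Z)\le s$ such that every blossom contains $Z$ or is disjoint from it, and $y=0$ on $Z$, possibly after a shift.
\end{Definition}

Grouping the nodes by smallest blossom and by value of $y$ finds an $s$-core, if there is one, in $\tO(m)$ time.

\begin{Definition}(\emph{Reduction, pieces})
Let $H_1,\dots,H_k$ be connected graphs whose edge sets are disjoint subsets of $E(H)$. An instance $(H,c)$ \emph{reduces in time $t$} to the \emph{pieces} $H_i$ if it can be solved in time $t$ plus the time to solve one instance on each $H_i$. The costs on a piece may depend on the solutions for earlier pieces.
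\end{Definition}

This section proves the following theorem.

\begin{Theorem}\label{Reduce}
Let $(H,c)$ be a connected instance, and let $\tilde c$ be another cost function.
\begin{description}
\item[(i)] Suppose that $|c(e)-\tilde c(e)|\le\tau$ for all $e$, and that a certificate for $\tilde c$ is given. Then $(H,c)$ reduces in time $\tO(m)$ to pieces with at most $m-\beta(4n^2\tau)$ edges each.
\item[(ii)] Suppose that $\tilde c$ has at most $b\ge1$ non-zero entries, and that we are given a state for $\tilde c$ with at most $b$ exposed nodes and no $s$-core. Then $(H,c)$ reduces in time $\tO(bm)$ to pieces each of which has fewer than $m-s/2$ edges, or is bipartite while $H$ is not.
\end{description}
In both cases the pieces of a bipartite graph are bipartite.
\end{Theorem}

Note that (ii) assumes no relation between $c$ and $\tilde c$.

Fix a certificate of $(H,\tilde c)$. Let $H^+$ be $H$ with a new node $a$ joined to every $v$, where $\tilde c(av)=Y(v)$ and $y_a=0$. The new edges are tight. So for each node $v$ of $H^+$, some matching missing only $v$ makes the right side of (\ref{gap}) zero, and has cost $D-Y(v)$.

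Choose a family $\cal B$ of blossoms and a set $E'\subseteq E(H^+)$ containing all tight edges. Call a matching \emph{admissible} if it lies in $E'$ and has $(|B|-1)/2$ edges in each $B\in\cal B$. For $B\in{\cal B}\cup\{V(H^+)\}$, let $J_B$ consist of the edges of $E'$ inside $B$, with the maximal members of $\cal B$ properly contained in $B$ shrunk. The graph $J_B$ is factor-critical, and $M$ covers all its nodes but one. Let $H_B$ be $J_B$ without that node. The graphs $H_B$ have perfect matchings and use disjoint sets of edges of $H$.

\begin{Lemma}\label{Admissible}
For any costs $c$ on $H^+$, let $g(v)$ be the least cost of an admissible matching missing only $v$. We can compute $g$, and a matching attaining $g(a)$, in $\tO(m)$ time plus the time to solve one instance on each $H_B$.
\end{Lemma}

\pf Let $g_B(v)$ be the corresponding minimum inside $B$, and put $g_{\{v\}}(v)=0$. Treat the sets from the inside out. Give an edge $uv$ of $J_B$, joining nodes $C\ni u$ and $C'\ni v$, the cost $c(uv)+g_C(u)+g_{C'}(v)$. Solve $H_B$, and compute the function $f$ of $J_B$ by Lemma~\ref{Critical}(i). An admissible matching misses exactly one node of each $C$ by its edges inside $C$. Hence $g_B(v)=g_C(v)+f(C)$ for $v\in C$. We store these values with one offset per set and merge smaller sets into larger ones, which takes $\tO(m)$ time in all. The matching is then read off from the outside in.
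\done

\pfof{Reduce}
A bipartite graph has no blossoms, so the pieces constructed for it below are subgraphs of it.

(i) Take ${\cal B}=\{B:z_B>n\tau\}$ and $E'=\{e:\slk(e)\le n\tau\}$, and put $c=\tilde c$ on the edges at $a$. A $c$-optimal matching missing only $v$ has $n/2$ edges, so it is within $n\tau$ of being $\tilde c$-optimal. By (\ref{gap}) it is admissible. Thus $g$ is the function $f$ of $(H^+,c)$, and Lemmas~\ref{Admissible} and~\ref{Critical}(ii) solve $(H,c)$. The pieces are the components of the graphs $H_B$.

Fix $B$ and put $\pi(v)=Y(v)-\sum_{B'\supseteq B}z_{B'}$. A blossom containing both ends of an edge $e$ of $H_B$ contains $B$ or has $z\le n\tau$. So (\ref{edge}) gives $|c^\pi(e)|\le\tau+n\tau+2n^2\tau\le4n^2\tau$. Hence $\beta(4n^2\tau)\le m-|E(H_B)|$.

\smallskip
(ii) Match each exposed node $x$ to a new pendant node $x'$, with $y_{x'}=0$ and $\tilde c(xx')=Y(x)$. This gives a certificate on a graph $H'$. Let $T$ consist of the new edges and the edges with $\tilde c\ne0$, so $|T|\le2b$. Apply the construction above to $H'$, taking all blossoms and only the tight edges. Put $c=0$ on the edges outside $H$.

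By (\ref{gap}), a matching missing one node is $\tilde c$-optimal exactly when it is admissible. So, for the costs $\Lambda\tilde c+c$ with $\Lambda$ large,
\[
f(v)=\Lambda(D-Y(v))+g(v).
\]
We keep $\Lambda$ as a symbol and compare pairs of coefficients lexicographically. Lemma~\ref{Admissible}, which does not involve $\Lambda$, and Lemma~\ref{Critical}(ii) solve $(H',\Lambda\tilde c+c)$. Lemma~\ref{Update} then solves $(H,c)$ in $\tO(bm)$ time. To remove $\Lambda$ from this certificate, add a node joined to all others at cost zero and apply both parts of Lemma~\ref{Critical}. The function $f$ of that graph does not involve $\Lambda$.

It remains to solve the instances on the graphs $H_B$. From each $H_B$ delete the ends of edges of $T$, the shrunk blossoms containing an edge of $T$, and the mates of all these nodes. The components of what remains are the pieces. Each $H_B$ lost $\cO(b)$ nodes, so Lemma~\ref{Update} restores them in $\tO(bm)$ total time.

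Call $y_v$ the \emph{value} of a node $v$, and $z_B$ the value of a shrunk blossom $B$.

\claim{i}{A blossom containing no edge of $T$ contains no smaller blossom, and $y=0$ on it.}
By induction the claim holds for its children. Shrink them. The ends of each remaining tight edge then have opposite values. These edges form a connected non-bipartite graph, so all values are zero. Since blossoms have positive values, there are no children.
\claimend{i}

Hence adjacent nodes of a piece have opposite values. If the values are non-zero, the piece is bipartite. If they are zero, its nodes are nodes of $H$ that have $y=0$ and lie in the same blossoms. When $H$ is bipartite, a shift turns the first case into the second. In the second case, a piece with at least $m-s/2$ edges would be an $s$-core.
\done

\section{Finding a good potential in $m^{1+o(1)}$}\label{Pot}

\begin{Theorem}\label{Potential}
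There are $\gamma=m^{o(1)}$ and $\Gamma=2^{\cO(\log^2m)}$ such that, in $m^{1+o(1)}$ time, we can compute a potential $\pi$ which, with probability at least $1-m^{-2}$, satisfies $\nu_\pi(\Gamma x)\le\gamma\beta(x)$ for all $x\ge0$.
\end{Theorem}

We propagate values along a random forest, as in the rounding of unique games by Gupta and Talwar \cite{GT}. The forests follow R\"acke \cite{Racke}, and their alternation with sparsification follows Madry \cite{Madry}. We use two results on graphs with at most $4m$ edges.
\begin{itemize}
\item For positive edge lengths $\ell$, one can find in near-linear time a spanning tree $T$ such that the average of $\mathrm{dist}_T(u,v)/\ell(uv)$ over all edges is at most $\sigma=\Theta(\log^3m)$ \cite{EEST}.
\item From an edge-weighted graph with $k$ nodes one can sample, in near-linear time, a reweighted subgraph (a \emph{sparsifier}) that preserves the expected weight of each edge. With probability at least $1-1/m$ it has $\cO(k\log m)$ edges and every cut keeps at least half its weight \cite{BK}.
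\end{itemize}
We round the sampling probabilities up to powers of two, so that all auxiliary numbers have $m^{o(1)}$ bits. Let $\rho=2^{\lceil\sqrt{\log m}\rceil}$. The \emph{load} of an edge of a spanning tree is the weight of its fundamental cut.

\begin{Lemma}\label{Forest}
In a connected graph with $k\le2m$ edges and weights $u>0$ we can sample, in $km^{o(1)}$ time, a spanning tree $T$ and a forest $\Phi\subseteq T$ with $|T\setminus\Phi|\le2\sigma k/\rho$, such that ${\bf E}[{\bf 1}_{e\in\Phi}\,\mathrm{load}(e)]=\cO(\sigma)u_e$ for each edge $e$.
\end{Lemma}

\pf Start with $\omega_e=1$ and perform $\rho$ rounds. In a round let $\Omega=\sum_e\omega_e$ and $\omega'_e=\lceil k\omega_e/\Omega\rceil$. Take $\omega'_e$ copies of each edge $e$, of length $\omega'_e/u_e$. There are at most $2k$ copies. Let $T$ be the tree of \cite{EEST}, and put $l_e=\mathrm{load}(e)/u_e$ for $e\in T$. Then
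\[
\sum_{e\in T}\omega'_el_e=\sum_{e}u_e\,\mathrm{dist}_T(e)\le2\sigma k .
\]
So $\Phi=\{e\in T:l_e\le\rho\}$ omits at most $2\sigma k/\rho$ edges of $T$, and $\sum_{e\in T}\omega_el_e\le2\sigma\Omega$. Multiply $\omega_e$ by $1+l_e/\rho\ge2^{l_e/\rho}$ for each $e\in\Phi$.

At the end $\Omega\le k(1+2\sigma/\rho)^\rho\le k\exp(2\sigma)$. Taking logarithms, the average of ${\bf 1}_{e\in\Phi}\,l_e$ over the rounds is $\cO(\sigma)$ for each $e$. Return the pair $(T,\Phi)$ of a random round.
\done

\pfof{Potential}
We first treat connected directed graphs with arc weights $u$ and at most $2n$ nodes. Here the \emph{residual} of an arc $vw$ under a node function $p$ is $c(vw)+p(v)-p(w)$.

Sample $T$ and $\Phi$. Choose $q$ giving residual zero on $\Phi$, replace the costs by their residuals, contract $\Phi$ and discard loops. If one node is left, return $q$. Otherwise apply the procedure to a sparsifier, obtaining $p$, and return $q+p$. Each level divides the number of arcs by $\rho/\log^{\cO(1)}m$, so the depth is $\cO(\sqrt{\log m})$. Let $\cal E$ be the event that all sparsifiers have the stated properties; it has probability $1-o(1)$. If a sparsifier is too large or disconnected, we return zero.

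\claim{i}{Fix $p^*$ and $x$, and let $F$ be the set of arcs whose residual under $p^*$ exceeds $x$ in absolute value. If the depth is at most $d$, let $F^{\rm out}$ be the set of arcs whose residual under the output exceeds $(12n^2)^dx$ in absolute value. Then ${\bf E}[{\bf 1}_{\cal E}\,u(F^{\rm out})]\le\cO(\sigma)^d\,u(F)$.}
For each $e\in\Phi$, add a constant to $p^*$ on one side of $T-e$ so that $e$ gets residual zero. This affects no other arc of $T$. The result has the form $q+p'$, with $p'$ constant on the components of $\Phi$. Let $F'$ be the union of $F$ and the fundamental cuts of the arcs in $F\cap\Phi$. Outside $F'$ the new residuals are at most $2nx$ in absolute value. By Lemma~\ref{Forest}, ${\bf E}\,u(F')=\cO(\sigma)u(F)$. This settles the case in which one node is left.

Otherwise let $u'$ be the weights of the sparsifier, so that $u'(F')$ has expectation $u(F')$. Let $F''$ be its set of arcs whose residual under $p$ exceeds $x'=(12n^2)^{d-1}2nx$ in absolute value. By induction, the expectation of ${\bf 1}_{\cal E}\,u'(F'')$ is at most $\cO(\sigma)^{d-1}u'(F')$.

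Delete $F'\cup F''$ from the sparsifier. Along a remaining arc $p-p'$ changes by at most $2x'$, so within a component it varies by at most $4nx'$. Hence an arc of the contracted graph that is not in $F'$ and has both ends in one component has residual at most $(4n+1)x'\le(12n^2)^dx$ in absolute value. Summing over the cuts of the components shows that, on $\cal E$, the arcs between components have weight at most $2u'(F'\cup F'')$. So $u(F^{\rm out})\le u(F')+2u'(F'\cup F'')$, and the claim follows.
\claimend{i}

Now replace each node $v$ of $H$ by $v',v''$, and each edge $vw$ by the arcs $v'w''$ and $w'v''$, of cost $c(vw)$ and weight one. Run the procedure on each component, obtaining $p$, and put $\pi(v)=(p(v'')-p(v'))/2$. Then $c^\pi(vw)$ is the mean of the residuals of the two arcs. Conversely, a potential $\pi^*$ gives $p^*(v'')=-p^*(v')=\pi^*(v)$, with both residuals equal to $c^{\pi^*}(vw)$. Thus ${\bf E}[{\bf 1}_{\cal E}\,\nu_\pi(\Gamma_0x)]\le\gamma_0\beta(x)$ for each $x$, where $\gamma_0=m^{o(1)}$ and $\Gamma_0=m^{\cO(\sqrt{\log m})}$.

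For $-1\le i\le\lceil\log_2m\rceil$ let $x_i$ be the least $x\ge0$ with $\beta(x)\le2^i$. Apply Markov's inequality at these points and use monotonicity between them. With probability at least $1/2$, the potential $\pi$ is \emph{good}: $\nu_\pi(\Gamma_0x)\le\gamma_1\beta(x)$ for all $x$, where $\gamma_1=\cO(\gamma_0\log m)$.

Draw $\lceil2\log_2m\rceil$ independent potentials. Return one of them, $\pi$, such that $\nu_\pi(\Gamma_0x)\le\gamma_1\nu_{\pi'}(x)$ for all $x$ and all drawn $\pi'$, or any of them if none qualifies. The condition is tested by sorting. A good potential qualifies. If a good potential was drawn, every qualifying $\pi$ satisfies $\nu_\pi(\Gamma_0^2x)\le\gamma_1^2\beta(x)$ for all $x$.
\done

\section{Instances with few non-zero costs}\label{Few}

\begin{Theorem}\label{Sparse}
Let $(H,\tilde c)$ be a connected instance, and let $1\le r\le b$ and $s\ge1$ be integers. Suppose that $\tilde c$ has at most $b$ non-zero entries. Suppose also that all but at most $r$ of them are integer multiples of some $\tau>0$, of absolute value less than $2^L\tau$, where $L=\log^{\cO(1)}m$. Then we can compute
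\begin{description}
\item[(a)] a certificate, or
\item[(b)] a state with $\tO(r)$ exposed nodes and no $s$-core.
\end{description}
The expected time is $m^{o(1)}(bm^\kappa/r+rs)$, not counting a further $\tO(rm)$ time in outcome (b). Outcome (b) occurs only if $s\le m/20$.
\end{Theorem}

To \emph{saturate} a state is to find a maximum matching of its tight graph and to augment $M$ along the augmenting paths in the symmetric difference. This takes expected time $m^{\kappa+o(1)}$ and exposes no new node.

The first lemma adapts the treatment of large and small blossoms by Duan, Pettie and Su \cite{DPS} to sparse costs.

\begin{Lemma}\label{Scaling}
Let an instance have integer costs of absolute value less than $2^L$, at most $b$ of them non-zero, and let $1\le r\le b$. A state with at most $(L+1)r$ exposed nodes can be found in expected time $(L+1)bm^{\kappa+o(1)}/r$.
\end{Lemma}

\pf Let $c_i=2\lfloor c/2^{L-i}\rfloor$ for $0\le i\le L$. Then $c_L=2c$, and $c_i-2c_{i-1}$ equals $2$ on at most $b$ edges and $0$ on the others. Scale $i$ deletes at most $r$ nodes and ends with an integral certificate for $c_i$ on the remaining graph. After the last scale we halve the dual variables and insert the deleted nodes as exposed nodes.

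Call a blossom \emph{large} if its volume in $H$ exceeds $8m/r$, and \emph{small} otherwise. The \emph{gap} of a state is the optimal cost minus $D$. It is non-negative by (\ref{gap}).

\claim{i}{In $\tO(bm/r)$ time we can start scale $i$ with an integral state for $c_i$ in which $Y$ is even at every exposed node, and whose gap is at most $4b+2\zeta$. Here $\zeta$ is the sum of $z_B$ over the large blossoms of the previous certificate, and $\zeta=0$ for $i=0$.}
For $i=0$ the costs are $0$ or $-2$. Take the empty matching, with $y=-2$ at the ends of the edges of non-zero cost and $y=0$ elsewhere.

For $i>0$ double the dual variables, discard the large blossoms, and unmatch every edge that is not inside a small blossom. This is a state for $2c_{i-1}$ with gap $2\zeta$ and even dual variables. Denote its function $Y$ by $\bar Y$. The costs of edges not inside a blossom can be raised at once.

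Let $B$ be a maximal blossom containing $k\ge1$ edges whose cost must rise, and work in $H[B]$. Free one end of each such edge and raise its cost. Then search from each of the $\cO(k)$ exposed nodes. Stop a search when it augments, or when an outer node $v$ has $Y(v)=\bar Y(v)$; in the latter case make $v$ exposed in place of the root. By (\ref{edge}), $Y$ has constant parity on a search tree, so all dual steps are integral.

In the end $Y\le\bar Y$ on $B$, so the edges leaving $B$ have non-negative slack. Moreover $Y=\bar Y$ on the set $X$ of exposed nodes of $B$. If $M'$ is the new matching in $B$, then $B$ contributes $c_i(M')+\sum_{x\in X}\bar Y(x)$ to $D$. By (\ref{gap}) for the old state on $H[B]$, and since $c_i\ge2c_{i-1}$, this is at least its old contribution. So $D$ has not decreased, while the optimal cost has risen by at most $2b$. We made $\cO(b)$ operations in graphs with $\cO(m/r)$ edges.
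\claimend{i}

Now repeat the following. Saturate the state. If at most $r$ nodes are exposed, free them, delete them and end the scale. Otherwise grow the alternating forest from all exposed nodes, and make a dual step of length one. This step is feasible. Indeed, $Y$ has the same parity at all exposed nodes, hence on the whole forest, so edges between different outer sets have even positive slack. The other quantities that limit the step are positive integers.

Each step lowers the gap by more than $r$. It raises $z$ on at most $r/4$ large blossoms, as these are disjoint. Large blossoms gain in no other way. So the number $t_i$ of steps in scale $i$ satisfies $t_i\le4b/r+t_{i-1}/2$, with $t_{-1}=0$. Hence $t_i\le8b/r$.
\done

The second lemma removes the remaining exposed nodes. Stopping a search at a random place is an idea from the local connectivity algorithm of Forster et al.\ \cite{FNSYY}.

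\begin{Lemma}\label{Repair}
Given a state of a connected instance with at most $r\ge1$ exposed nodes, we can compute a certificate, or a state with at most $r+2$ exposed nodes and no $s$-core. The expected time is $m^{\kappa+o(1)}+\tO(rs)$, not counting a further $\tO(rm)$ time in the second outcome, which occurs only if $s\le m/20$.
\end{Lemma}

\pf If $s>m/20$, use Lemma~\ref{Update}. Otherwise, if the state has no $s$-core, return it. If it has one, make the shift, if any, and free a node of the core. Call a node \emph{quiet} if it has $y=0$ and lies in no blossom. The nodes that are not quiet now have volume at most $s$. We keep this property between searches.

We work in rounds. In a round, while some exposed node has not been \emph{parked} in that round, we search from it, after choosing $t$ uniformly in $\{1,\dots,10s\}$. Consider the nodes one at a time as they become outer, starting with the root. Such a node is
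\begin{itemize}
\item \emph{fresh} if it is quiet at that moment;
\item \emph{old} if it is not fresh and was not quiet when the search began;
\item \emph{late} otherwise.
\end{itemize}
If a fresh node $v$ brings the volume of the fresh nodes to $t$ or more, stop before scanning $v$, make $v$ exposed in place of the root, and call it parked. The search may also end earlier by an augmentation. We \emph{abort}, returning the current state, as soon as the late nodes have volume more than $s$. We also abort if, after a search, the nodes that are not quiet have volume more than $s$.

A search scans nodes of volume at most $12s$, so it takes $\tO(s)$ time. A parked node stays quiet while it is exposed. When all exposed nodes are parked, we saturate the state and end the round.

\claim{i}{A state at which we abort has no $s$-core.}
A late node was an inner singleton during a dual step, and was then absorbed in an outer set. So it has $y<0$ for the rest of the search. Hence, in both kinds of abort, the nodes that are not quiet have volume more than $s$, and no core consists of quiet nodes.

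A node that has $y>0$ or lies in a blossom was not quiet when the last search began, or was scanned in that search. Such nodes have volume at most $12s$. But a core inside a blossom has volume at least $2m-s$. A core that needs a non-zero shift has $y>0$ on its part in one side of the bipartition, which has volume at least $m-s$. Both are impossible, since $m\ge20s$.
\claimend{i}

\claim{ii}{Suppose that some certificate has an $s$-core. If a round starts with $k$ exposed nodes, then the expected number at its end is at most $k/5$, counting zero if we abort.}
Fix such a certificate $(M^*,y^*,z^*)$ and its core $Z^*$, with $y^*=0$ on $Z^*$. Until it stops, a search does not depend on $t$. So it parks a given node $v$ with probability at most $\deg(v)/10s$, and it parks outside $Z^*$ with probability at most $1/10$.

Let $M$ be the matching just before saturation. Its exposed nodes are paired by the paths of $M\triangle M^*$. Let $P$ be such a path with both ends in $Z^*$. Each blossom of the certificate contains both ends or neither, so by parity some edge of $M^*\triangle P$ leaves it. As $y^*=0$ at the two ends, summing the dual constraints over $M^*\triangle P$ gives $c(M^*\triangle P)\ge c(M^*)$. Therefore $c(M\triangle P)\le c(M)$.

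Let $M'$ be obtained from $M$ by augmenting along all these paths. The exposed nodes of $M$ are quiet, so they have $Y=0$, and $c(M')\le c(M)=D$. Thus the right side of (\ref{gap}) vanishes for $M'$, and $M'$ induces a matching of the current tight graph. It misses at most twice as many nodes as were parked outside $Z^*$. Saturation does at least as well.
\claimend{ii}

Perform $\lceil3\log_2m\rceil$ rounds. If we have not aborted and exposed nodes remain, finish by Lemma~\ref{Update} in $\tO(rm)$ time. If the resulting certificate has no $s$-core, return it as the second outcome. Otherwise return it as the first. By Claim~(ii) this last event has probability at most $m^{-2}$, so it adds $\tO(1)$ to the expected time.
\done

\pfof{Sparse}
Delete the ends of the at most $r$ exceptional edges, and their mates in the known perfect matching. Apply Lemma~\ref{Scaling}, with $\tau$ as the unit. Insert the deleted nodes as exposed nodes, and apply Lemma~\ref{Repair}.
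\done

\section{Weighted matching in $m^{5/3+o(1)}$}\label{Alg}

\pfof{Matching}
Take two copies of the graph, with costs equal to minus the weights, and join the two copies of each node at cost zero. A cheapest perfect matching gives a maximum weight matching. So it suffices to solve a connected instance $(H,c)$. If $m$ is below a constant we use Lemma~\ref{Update}. Otherwise let
\[
U=m^{(1+\kappa)/3},\qquad r=\lceil m^\kappa/U\rceil,\qquad K=\lceil m/U\rceil .
\]
Each of $m^\kappa/r$, $rK$ and $m/K$ is $\cO(U)$. The algorithm is as follows.

\begin{enumerate}
\item Compute $\pi$ by Theorem~\ref{Potential}, replace $c$ by $c^\pi$, and write $\nu=\nu_\pi$. Let $\tau_0$ be the $r$-th largest value of $|c(e)|$. If $\tau_0=0$, solve the instance by Lemma~\ref{Update}, starting from the trivial certificate for zero costs, and stop.
\item Let $P$ be the least power of two with $P\ge4n^2\Gamma$, and put $\tau_j=\tau_0/P^j$. Take the least $j\ge1$ with $\nu(\tau_{j+1})\le2\nu(\tau_j)$. Since $\nu(\tau_1)\ge r$, we have $j\le1+\log_2m$. Put $\tau=\tau_{j+1}$ and $b=\nu(\tau)\ge r$.
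\item Put $\tilde c(e)=0$ if $|c(e)|\le\tau$, and $\tilde c(e)=c(e)$ if $|c(e)|>\tau_0$. Round the other costs down to multiples of $\tau$. This takes $\tO(1)$ halvings, additions and comparisons per edge.
\item Apply Theorem~\ref{Sparse} to $\tilde c$, with $s=bK$. Then apply Theorem~\ref{Reduce}(i) in outcome (a), and Theorem~\ref{Reduce}(ii) in outcome (b). Solve the pieces recursively.
\end{enumerate}
The output is a certificate whatever the random choices.

Let $d\le m$ be the largest integer such that every piece has at most $m-d$ edges, or is bipartite while $H$ is not.

\claim{i}{The expected time of a call, without its recursive calls, is at most $m^{o(1)}U\,{\bf E}\,d$.}
Suppose that $\pi$ satisfies the inequality of Theorem~\ref{Potential}. If we stop in Step 1, then $d=m$ and the time is $m^{o(1)}rm\le m^{o(1)}Ud$. Otherwise Steps 1--3 and Theorem~\ref{Sparse} take expected time $m^{o(1)}(bm^\kappa/r+rbK)=m^{o(1)}Ub$. In outcome (a) the remaining time is $\tO(m)=\tO(Ub)$, and
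\[
d\ge\beta(4n^2\tau)\ge\nu(4n^2\Gamma\tau)/\gamma\ge\nu(\tau_j)/\gamma\ge b/2\gamma .
\]
In outcome (b) we have $d\ge bK/2$, and the remaining time is $\tO(bm)=\tO(Ud)$. In all these cases $d\ge1$.

With probability at most $m^{-2}$ the potential fails. The expected time is then at most $m^{2+o(1)}$, which does not affect the bound.
\claimend{i}

Fix a small $\varepsilon>0$ and let $\theta=(4+\kappa)/3+\varepsilon$, so $5/3<\theta<2$. Define $\Psi(H)=Am^\theta$ if $H$ is bipartite and $\Psi(H)=2Am^\theta$ otherwise, where $A$ is a constant. A piece $H_i$ with $m_i$ edges satisfies
\[
\frac{\Psi(H_i)}{m_i}\le\frac{\Psi(H)}m\max\Bigl\{\Bigl(1-\frac dm\Bigr)^{\theta-1},\frac12\Bigr\}\le\frac{\Psi(H)}m\Bigl(1-\frac d{2m}\Bigr).
\]
As $\sum_im_i\le m$, we get $\Psi(H)-\sum_i\Psi(H_i)\ge Am^\varepsilon Ud/2$. By Claim~(i), if $A$ is large enough, the expected decrease of $\Psi$ pays for the call. By induction on $k$, the first $k$ levels of the recursion take expected time at most $\Psi(H)$, whatever the costs. So the total expected time is $\cO(m^\theta)$. The algorithm does not depend on $\varepsilon$, and the theorem follows.
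\done

\section{Finding and solving the strips in $\cO(|E|)$}\label{Strips}

We return to a claw-free graph $G(V,E)$. After deleting nodes, we may assume that all weights are positive. We write $N(v)$ and $N[v]$ for open and closed neighborhoods, and $\alpha$ for the stability number. A \emph{net} is a triangle with a pendant edge at each node.

\begin{Theorem}\label{ToMatching}
The MWSS problem in a claw-free graph reduces in $\cO(|V|+|E|)$ time to one maximum weight matching problem with at most $3|V|$ edges.
\end{Theorem}

We recall the decomposition of \cite{NS}. Let $G$ be connected, with $\alpha(G)\ge4$, and let $S$ be a maximal stable set. A node outside $S$ is \emph{free} or \emph{bound} according as it has one or two neighbors in $S$. The set $S$ is \emph{canonical} if, for each $s\in S$, the set $F(s)$ of free neighbors of $s$ is a clique.

For each $s\in S$ such that $N[s]$ has a unique cover by two maximal cliques (possibly equal), put these cliques in the family $\cal C$. Consider the graph of the edges between different sets $F(s)$, and let $\cal F$ consist of its components that are maximal cliques of $G$. A maximal clique $Q$ is \emph{weakly normal} if $N(q)\setminus Q$ is a clique for each $q\in Q$. The family $\cal S$ consists of the weakly normal members of ${\cal C}\cup{\cal F}$, except for each pair $Q,Q'$ of them with $N(Q\cap Q')\not\subseteq Q\cup Q'$.

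An edge of $Q\in\cal S$ is \emph{rigid} if its ends lie in the same members of $\cal S$ and have a common neighbor outside $Q$. The components formed by the rigid edges in $Q$ are its \emph{spikes}. Delete all edges between different spikes of the same clique. The components of the remaining graph are the \emph{strips}.

\begin{Theorem}\label{NSthm}{\rm\cite[Section~4 and Theorem~5.1]{NS}}
A canonical set $S$ can be found in $\cO(|E|)$ time. For such a set, each node lies in at most two members of $\cal S$, and distinct spikes are disjoint. Each strip is claw-free, contains at most two spikes, and is net-free or has $\alpha\le3$.
\end{Theorem}

We also use a counting device from \cite{NS17,NS}. Let $n(x,Q)=|N(x)\cap Q|$. Two non-adjacent nodes $x,y$ outside a clique $Q$ cannot have both a common neighbor and a common non-neighbor in $Q$. Hence:
\begin{quote}
$(*)$ they have a common neighbor in $Q$ exactly when $n(x,Q)+n(y,Q)>|Q|$, and a common non-neighbor in $Q$ exactly when this sum is less than $|Q|$.
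\end{quote}

\begin{Lemma}\label{FindStrips}
The family $\cal S$ and the strips can be found in $\cO(|E|)$ time.
\end{Lemma}

\pf Since $N(s)$ has no stable triple, $N[s]$ spans $\Omega(|N(s)|^2)$ edges. Each node has at most two neighbors in $S$, so $\sum_{s\in S}|N(s)|^2=\cO(|E|)$. Thus we can build the adjacency matrices of all sets $N(s)$ and, as in \cite[Theorem~5.2]{NS}, find $\cal C$ by two-coloring their complements. For a set $Q$, the non-zero numbers $n(x,Q)$ are found in $\cO(\vol(Q))$ time, which gives $\cal F$. Each node lies in at most four members of ${\cal C}\cup{\cal F}$.

Let $Q\in\cal C$ contain $s\in S$. If two non-adjacent nodes outside $Q$ have a common neighbor in $Q$, then one of them is adjacent to $s$. For each $x\in N(s)\setminus Q$, count the nodes $y\notin Q$ with $n(y,Q)>|Q|-n(x,Q)$, using a cumulative table for $Q$. Then count those among them that lie in $N[x]$. By $(*)$, $Q$ is weakly normal exactly when the two counts agree for all $x$. This takes $\cO(\vol(N[s]))$ time.

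Let $Q\in\cal F$ and $q\in Q\cap F(s)$, and let $W$ be the set of bound neighbors of $s$. Then $N(q)\setminus Q=\{s\}\cup(F(s)\setminus Q)\cup(N(q)\cap W)$. So, at each $s$ and for all such $q$, we must test whether
\begin{description}
\item[(a)] every node of $N(q)\cap W$ is adjacent to all of $F(s)\setminus Q$;
\item[(b)] $N(q)\cap W$ is a clique.
\end{description}
For each $x\in W$ record whether it has non-neighbors in $F(s)$, and which member of $\cal F$, if any, contains them all. This decides (a) for all $q$ in $\cO(|N(s)|^2)$ time. If $Q$ passes (a) at $s$ but a pair $x,y$ violates (b), then $x$ and $y$ are adjacent to all of $F(s)\setminus Q$. So every other member of $\cal F$ meeting $F(s)$ also fails (b). It therefore suffices to test (b) for one of the cliques that pass (a) at $s$. Applying $(*)$ to $Q\cap F(s)$ does this in $\cO(|N(s)|^2)$ time.

To obtain $\cal S$, check for each edge $uv$, and each pair of weakly normal cliques found that contain $u$, whether one of them contains $v$. Finally, for each node $x$, group its neighbors by the members of $\cal S$ containing them. Join by a path each group that lies in a member not containing $x$. The components of the union of these paths, together with the remaining single nodes of the cliques, are the spikes.
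\done

\begin{Lemma}\label{Three}
In a claw-free graph we can, in $\cO(|V|+|E|)$ time, find an MWSS or conclude that $\alpha\ge4$.
\end{Lemma}

\pf The algorithm of \cite{NS17} does this in linear time, apart from $\cO(1)$ calls to the following task, made when $\alpha\le3$ and hence $|V|^2=\cO(|V|+|E|)$. Given disjoint sets $X,Y$ and a clique $Q$ disjoint from both, find a heaviest stable triple with one node in each. We solve the task in $\cO(|V|^2)$ time.

Sort $Y$ and $Q=\{q_1,\dots,q_p\}$ by decreasing weight. Let $Q_i=\{q_1,\dots,q_i\}$, and tabulate $n(v,Q_i)$. For each $x\in X$ set $k=p+1$ and scan the non-neighbors $y\in Y$ of $x$ in order. While $k>1$ and $x,y$ have a common non-neighbor in $Q_{k-1}$, decrease $k$. By $(*)$ each test takes constant time. If $k$ has changed, record $\{x,y,q_k\}$, which is the best triple containing $x$ and $y$. If it has not, any stable triple containing $x$ and $y$ is no heavier than one recorded earlier. Each $x$ takes $\cO(|V|)$ time.
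\done

\begin{Lemma}\label{NetFree}
An MWSS of a connected \{claw, net\}-free graph can be found in $\cO(|V|+|E|)$ time.
\end{Lemma}

\pf Let $L_j$ be the set of nodes at distance $j$ from a root $o$. A \emph{parent} of a node of $L_j$ is a neighbor in $L_{j-1}$. The second assertion below is due to Pulleyblank and Shepherd \cite{PS}.

\claim{i}{For $j\ge3$, parents of two non-adjacent nodes of $L_j$ are distinct and non-adjacent. No level contains a stable triple.}
Let $x,y\in L_j$ be non-adjacent, with parents $x',y'$. For $j\ge2$ they have no common parent, as it would be the center of a claw. Suppose that $j\ge3$ and $x'y'\in E$. A parent $g$ of $x'$ is adjacent to $y'$, by claw-freeness at $x'$. Then the triangle $x'y'g$ forms a net with $x$, $y$ and a parent of $g$.

It remains to exclude a stable triple in $L_2$. If its three parents span no edge or two edges, there is a claw. If they span one edge, this edge and $o$ form the triangle of a net. If they span three edges, they form the triangle of a net.
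\claimend{i}

Let $h$ be the last level for some root. If $h\le40$, then $\alpha$ is bounded and $|V|^2=\cO(|V|+|E|)$. In this case we use Lemma~\ref{Three}, or the $\cO(|V|\sqrt{|E|})$ algorithm of \cite{NS16} for \{claw, net\}-free graphs with $\alpha\ge4$.

Otherwise take a shortest path of length $h$. Among its nodes at distance at least $15$ from both ends, let $u$ have least degree. The closed neighborhoods of every third such node are disjoint, so $|E|=\Omega(h\deg(u)^2)$. Claim~(i) and Tur\'an's theorem give $|E|=\Omega(|V|^2/h)$. Hence $|V|\deg(u)=\cO(|E|)$. An MWSS meets $N[u]$. So it suffices to find, after linear preprocessing, the best stable set containing a given $v\in N[u]$ in $\cO(|V|)$ time.

Number the path so that $u=q_0$, and take $o=q_{-6}$ as a new root. For $2\le j\le8$ let $A_j=L_j\cap N[q_{-6-j}]$ and $B_j=L_j\cap N[q_{-6+j}]$. Since the path is shortest, no set $A_j$ meets or is adjacent to a set $B_{j'}$. By Claim~(i), $A_j$ and $B_j$ are cliques and partition $L_j$.

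If $A_2$ and $B_2$ lie in different components of $G-N[o]$ (the \emph{linear case}), let $\hat G=G$. Otherwise (the \emph{circular case}) let $\hat G$ consist of copies $G^i$, $i\in\mathbb Z$, where each edge $xy$ with $x\in L_1$ and $y\in B_2$ is replaced by the edges $x^iy^{i+1}$. Its root is $o^0$. A path between two copies of one node projects to a closed walk that passes between $B_2$ and $A_2$ outside $N[o]$. This walk reaches $L_9$, so its length is at least $14$. Hence connected induced subgraphs of $\hat G$ with at most six nodes project isomorphically, and $\hat G$ is \{claw, net\}-free.

Delete the closed neighborhood of the root from $\hat G$, and take the component containing $B_2$ (in the circular case, $B_2^1$). By Claim~(i), its intersections $K_2,K_3,\dots$ with the levels of $\hat G$ are cliques. For $v\in K_i$ let $R(v)$ be the set of its non-neighbors in the later cliques.

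\claim{ii}{If $v\in K_i$, $i\ge3$ and $K_{i+2}\ne\emptyset$, then $\hat G-N[v]$ has two components, and $R(v)$ is one of them.}
The clique $K_i\subseteq N[v]$ separates $R(v)$ from the other nodes, each of which reaches the root through parents outside $N[v]$. The cliques from $K_{i+2}$ on form a connected subset of $R(v)$. Take an edge $yy'$ with $y\in K_{i+1}$ and $y'\in K_{i+2}$, and let $x\in K_{i+1}\setminus N(v)$. If $y\notin N(v)$, then $x$ reaches $y'$ through $y$. Otherwise $xy'$ is an edge, by claw-freeness at $y$.
\claimend{ii}

Let $v\in K_l$. For $x$ in a later clique, let $\varphi(x)$ be the largest weight of a stable set whose first node is $v$ and whose last node is $x$, or $-\infty$ if there is none. On $K_l$ put $\varphi(v)=w(v)$, and $\varphi=-\infty$ elsewhere.

\claim{iii}{After linear preprocessing independent of $v$, the values $\varphi$ can be computed in constant time per node.}
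On $K_{l+1}$ this is clear. For $x\in K_{i+1}$ with $i>l$, the number $\varphi(x)-w(x)$ is the maximum of $\varphi$ over $K_l\cup\dots\cup K_{i-1}$ and over $K_i\setminus N(x)$.

Let $P(a)$ be the set of parents of $a$. If $a\in K_i\cap N(x)$ and $a'\in K_i\setminus N(x)$, then $P(a)\subseteq P(a')$, by claw-freeness at $a$. Let $k(x)$ be the largest $|P(a)|$ for $a\in K_i\cap N(x)$. Then $K_i\setminus N(x)$ consists of all $a'$ with $|P(a')|>k(x)$, together with some nodes with $|P(a')|=k(x)$. The latter all have the same parents, hence the same value of $\varphi-w$, so only the heaviest of them matters.

We find this node and $k(x)$ in advance, and sort each $K_i$ by $|P|$. This takes $\cO(\sum_i|K_i|^2)$ time, which is linear. Suffix maxima of $\varphi$ on $K_i$ then give each $\varphi(x)$ in constant time.
\claimend{iii}

Let $v\in N[u]$. In the linear case, the maximum of $\varphi$ solves the problem on $\{v\}\cup R(v)$. Claim~(ii), applied to $q_6$, shows that the root $q_6$ is also in the linear case. Using it with the path reversed, we solve the problem on the other component of $G-N[v]$.

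In the circular case, $R(v^1)$ contains all copies $G^i$ with $i\ge2$ and meets none with $i\le0$. By Claim~(ii), translation by one copy maps it onto $R(v^2)$. So each node of $G-N[v]$ has exactly one copy in the set $R(v^1)\setminus(N[v^2]\cup R(v^2))$, and this set contains no other nodes. An edge of $G-N[v]$ lifts to an edge between the two chosen copies, because $R(v^1)$ and $R(v^2)$ are components. Thus the set induces a copy of $G-N[v]$. It consists of the common non-neighbors of $v^1$ and $v^2$ in the cliques between them. So, starting from $v^1$, the required weight is $\varphi(v^2)-w(v)$. Only the copies $G^0,G^1,G^2$ need to be built.
\done

\pfof{ToMatching}
Treat each component of $G$ separately. By Lemma~\ref{Three} we may assume that $\alpha\ge4$. Find the strips by Lemma~\ref{FindStrips}. An \emph{end} of a strip is a pair $(A,Q)$, where $A$ is a spike of $Q\in\cal S$ contained in the strip. A spike lying in two cliques $Q,Q'$ has all its neighbors in $Q\cup Q'$, so it is a strip by itself. By Theorem~\ref{NSthm}, each strip $C$ therefore has at most two ends $(A_i,Q_i)$.

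For a set $I$ of ends, let $g_I$ be the largest weight of a stable set in $C-\bigcup_{i\notin I}A_i$. Lemmas~\ref{Three} and~\ref{NetFree} give all these numbers in linear total time.

Following \cite{FOS}, we replace each strip by a gadget. Take a node for each $Q\in\cal S$ and a node $x_C$ for each strip. Add an edge $x_CQ_i$ of weight $g_{\{i\}}-g_\emptyset$ for each end. If there are two ends and $Q_1\ne Q_2$, add an edge $Q_1Q_2$ of weight $g_{\{1,2\}}-g_\emptyset$.

A matching uses at most one edge of each gadget. So it selects a set $I$ of ends for each strip, with each clique used at most once, and every such selection arises in this way. A set is stable in $G$ exactly when it is stable in every strip and meets each $Q\in\cal S$ at most once. Hence the optimal weight in $G$ is the sum of the numbers $g_\emptyset$ plus the weight of a heaviest matching, and the selected stable sets attain it.
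\done

\section{Conclusion}

Theorem~\ref{ToMatching} and Theorem~\ref{Matching} solve the MWSS problem in a claw-free graph in expected time $\cO(|E|+|V|^{(4+\kappa)/3+o(1)})$. With $\kappa=1$ this proves Theorem~\ref{Main}. With $\kappa=3/2$ we get $\cO(|E|+|V|^{11/6+o(1)})$, independently of \cite{OAI}.

Both bounds are $\cO(|V|^2)$. In terms of $|V|$ alone this is optimal for adjacency-matrix input, since one must distinguish a complete graph from one with a missing edge. We have not obtained almost-linear time on sparse graphs, nor a deterministic algorithm. For real weights the exponent $5/3$ also remains above the exponent $3/2$ that scaling attains for matching with small integer weights.

\end{document}
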